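# The even K-groups of finite chain rings and the mod $p$ K-theory of $\mathbb Z/p^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal O$ be the ring of integers of a $p$-adic field, with uniformizer $\pi$. We give a closed formula for every even K-group of $\mathcal O/\pi^n$, and hence for the order of every positive-degree K-group. This extends the Dennis–Stein formula for $K_2$, and the Bass–Milnor–Serre formula for $SK_1$, to all degrees. We also give a closed formula for the number of cyclic $p$-primary summands of every K-group of $\mathbb Z/p^n$. Both main theorems hold at every prime.

## 1. Introduction

Let $L/\mathbb Q_p$ be a finite extension with ring of integers $\mathcal O$, uniformizer $\pi$, ramification index $e$ and residue field $\mathbb F_q$. Put $R=\mathcal O/\pi^n$. These rings are the finite commutative chain rings, and Swan asked for their K-groups in 1972 (see [AKN, §1]). Krause and Nikolaus [KN] computed $\mathrm{THH}_*(R)$ by descent from THH relative to $\mathbb S[z]$. That method, as developed in [LW] and [AKN], is our starting point.

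### Previous results

* Quillen [Q] computed $K_*(\mathbb F_q)$, which gives the prime-to-$p$ part of $K_*(R)$. Hesselholt and Madsen [HM1] settled the case $n\le e$, where $R$ has characteristic $p$.
* Dennis and Stein [DS] computed $K_2(R)$ for every $R$.
* Antieau, Krause and Nikolaus [AKN] gave an algorithm for each individual group $K_r(R)$, and proved that $K_{2i}(R)=0$ for large $i$. Extending a theorem of Angeltveit [An], they also proved
$$|K_{2i+1}(R)|=(q^{i+1}-1)\,q^{(i+1)(n-1)}\,|K_{2i}(R)|\qquad(i\ge1).\tag{1}$$
* Hahn, Levy and Senger [HLS] proved that $K_{2i}(\mathbb Z/p^n)$ is cyclic. They computed the syntomic cohomology of $\mathbb Z/p^n$ modulo $(p,v_1^{p^{n-2}})$, which gives its mod $p$ K-theory up to degree about $2(p-1)p^{n-2}$.
* Krause and Senger [KS] proved that $K_{2i}(\mathbb Z/p^n)\ne0$ exactly when $p-1\mid i$ and $i\le(p-1)p^{n-2}$.

To my knowledge, no general formula was known for the order of $K_{2i}(R)$ with $i\geq2$, even for $R=\mathbb Z/p^n$. Nor was a formula known in all degrees for the rank of $K_{2j-1}(\mathbb Z/p^n)$, a question singled out in [HLS].

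### New results

For a field $F$ of characteristic zero and $i\ge1$, let $p^{\omega_i(F)}$ be the order of $H^0(F,\mathbb Q_p/\mathbb Z_p(i))$. Write $[x]_{[0,\omega]}=\max(0,\min(\omega,\lfloor x\rfloor))$. Define
$$h(i)=\alpha+\frac{i}{p^\alpha(p-1)},\qquad \alpha=\lfloor\log_p i\rfloor .$$

**Theorem A.** *For all $L$, $n\ge1$ and $i\ge1$, the map $K_{2i}(\mathcal O;\mathbb Z_p)\to K_{2i}(R)$ is surjective, and*
$$K_{2i}(\mathcal O/\pi^n)\cong\mathbb Z/p^t,\qquad t=\Big[\frac ne-h(i)\Big]_{[0,\omega_i(L)]}.$$
*Consequently $|K_{2i+1}(\mathcal O/\pi^n)|=(q^{i+1}-1)\,q^{(i+1)(n-1)}\,p^t$.*

Since $h(1)=1/(p-1)$, the case $i=1$ is the Dennis–Stein formula. For $R=\mathbb Z/p^n$ and $i=(p-1)k$, the exponent is $t=[\,n-1-\lceil\log_pk\rceil\,]_{[0,\omega_i(\mathbb Q_p)]}$. This contains the Krause–Senger theorem.

Let $v$ denote the $p$-adic valuation.

**Theorem B.** *Let $n\ge2$ and $j\ge1$. Define integers $0\le\rho<p^n$ and $1\le\kappa\le p^{n-1}$ by $\rho\equiv j \pmod{p^n}$ and $(p-1)\kappa\equiv j\pmod{p^{n-1}}$. Then $r_j=\dim_{\mathbb F_p}K_{2j-1}(\mathbb Z/p^n)/p$ equals*
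$$\Big\lfloor\frac jp\Big\rfloor-\Big\lfloor\frac j{p^n}\Big\rfloor+\#\Big\{m\in\mathbb Z:\ \frac jp<m\le j,\ \ v(m)\le n-2,\ \ j\equiv(v(m)+1)m \bmod p^{v(m)+1}\Big\}+\varepsilon,$$
*where*
$$\varepsilon=\begin{cases}1&\text{if } j=(p-1)k \text{ with } k<p^{n-2}, \text{ or with } k=p^{n-2} \text{ and } p\nmid n,\\ (p-1)j/p^n&\text{if } p\mid n \text{ and } p^n\mid j,\\ -1&\text{if } p\kappa<\rho,\\ 0&\text{otherwise.}\end{cases}$$

For example, the $2$-rank of $K_{2j-1}(\mathbb Z/4)$ is $2s,\ 2s+1,\ s+1,\ 2s+1$ for $j=4s,\ 4s+1,\ 4s+2,\ 4s+3$ respectively. By universal coefficients, Theorems A and B give $K_*(\mathbb Z/p^n;\mathbb Z/p)$ in all degrees for odd $p$, and the orders of these groups for $p=2$.

Theorem A has a global consequence. Its case $i=1$ is the formula for $SK_1(\mathcal O_F,I)$ in the solution of the congruence subgroup problem [BaMS].

**Corollary C.** *Let $F$ be a number field, totally imaginary if $p=2$. Let $I\subset\mathcal O_F$ be a nonzero ideal and $i\ge1$. The $p$-part of $\ker\big(K_{2i-1}(\mathcal O_F,I)\to K_{2i-1}(\mathcal O_F)\big)$ is cyclic of order $p^t$, where*
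$$t=\min_{\mathfrak p\mid p}\Big[\frac{\operatorname{ord}_{\mathfrak p}I}{\operatorname{ord}_{\mathfrak p}p}-h(i)\Big]_{[0,\omega_i(F)]}.$$

We do not determine the orders of the individual cyclic summands of the odd groups. That part of Swan's problem remains open.

The formulas agree with the machine computations in [AKN1]. Theorem A matches the even groups listed for all six ramified quadratic extensions of $\mathbb Q_2$. Theorem B matches the ranks for $\mathbb Z/4$ with $j\le16$ and for $\mathbb Z/9$ with $j\le18$. The proofs do not use these computations.

### Method

The differentials in the complex of [AKN] have no known simple formula. We use only their leading terms and their effect on a family of fractional ideals (§2). This presents $K_{2i}(R)$ as a quotient of $K_{2i}(\mathcal O;\mathbb Z_p)$ by the values of a single residue-like functional on finitely many fractional ideals (§3). A Bott element then tells us exactly which fractional ideals the functional kills (§4). Modulo $p$, all these fractional ideals become powers of one variable, and the complex splits into blocks that can be solved by hand (§5).

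## 2. The syntomic complex

Let $W=W(\mathbb F_q)$ and $A=W[[z]]$, with the Frobenius lift $\varphi(z)=z^p$. Let $E\in W[z]$ be the Eisenstein polynomial of $\pi$, scaled so that $E(0)=p$. Put
$$d=\varphi(E),\qquad V^s=W[1/p][[z_0,\dots,z_s]],\qquad V=V^0,\qquad z=z_0 .$$
Infinite sums converge with respect to order of vanishing at the origin. The *leading term* of a series is its nonzero homogeneous part of lowest degree. We write $x_+=\max(x,0)$.

### 2.1. Results used

Let $S$ be $\mathcal O$ or $R$, and let $\mathbb Z_p(j)(S)$ be the syntomic complex of [BMS].

**(I1)** [AKN, §2]. Naturally in $S$, we have $K_{2j-1}(S;\mathbb Z_p)=H^1(\mathbb Z_p(j)(S))$ for $j\ge1$, and $K_{2j-2}(S;\mathbb Z_p)=H^2(\mathbb Z_p(j)(S))$ for $j\ge2$. Also $H^0(\mathbb Z_p(j)(R))=0$ for $j\ge1$. For $r>0$ the group $K_r(R)$ is finite, with prime-to-$p$ part $K_r(\mathbb F_q)$. In particular $K_{2i}(R)$ is a $p$-group for $i\geq1$.

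**(I2)** [HM2], [W, §VI.7]. For $i\ge1$, both $K_{2i}(\mathcal O;\mathbb Z_p)$ and the torsion subgroup of $K_{2i-1}(\mathcal O;\mathbb Z_p)$ are cyclic of order $p^{\omega_i(L)}$.

**(I3)** [AKN, §§2–4], [AKN2]. Let $X^s$ be the completed Frobenius-twisted prismatic cohomology of $S$ relative to $W[[z_0,\dots,z_s]]$, where $z_r\mapsto\pi$. Then $X^\bullet$ is a cosimplicial $\delta$-ring, natural in $S$. It has two multiplicative filtrations: the Nygaard filtration $N$, and a filtration $\mathrm F$ in which each $z_r$ has weight one. Each $N^aX^s$ is $\mathrm F$-complete, where $N^a=N^0$ for $a<0$. The following hold.

* **(a)** $N^1X^s=\ker(X^s\to S)$. The ideal $d(z_r)X^s$ is independent of $r$, and $\varphi(N^aX^s)\subset d^aX^s$.
* **(b)** $\operatorname{gr}_{\mathrm F}X^s$ is the divided power envelope of $W[z_0,\dots,z_s]$ along the ideal $J$ generated by the $z_r-z_0$, together with $z_0^n$ if $S=R$. Moreover $\operatorname{gr}_{\mathrm F}N^aX^s=\sum_r p^{(a-r)_+}J^{[r]}$.
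* **(c)** The Breuil–Kisin twist $X^\bullet\{1\}$ is an invertible $X^\bullet$-module with an isomorphism $\varphi^*X^\bullet\{1\}\cong d^{-1}X^\bullet\{1\}$. Modulo $\mathrm F^1$ it is $(W,\varphi/p)$. Finally,
$$\mathbb Z_p(j)(S)\simeq\operatorname{Tot}\operatorname{fib}\big(1-\varphi:N^jX^\bullet\{j\}\to X^\bullet\{j\}\big).$$

We write $A^\bullet$ for $X^\bullet$ when $S=\mathcal O$, and $D^\bullet$ when $S=R$. We omit the superscript $0$. By (b), $A^s\subset D^s\subset V^s$, the filtration $\mathrm F$ is the filtration by order of vanishing, and $A^0=A$.

The twist can be made explicit. Choose a generator $\sigma$ of $A\{1\}$ lifting $1\in W$. Then $\varphi\sigma=u\sigma/d$ with $u\in1+zA$. After multiplying $\sigma$ by $\prod_{r\ge0}\varphi^r(u)$, we may assume $u=1$. Put $\lambda=\prod_{r\ge0}\varphi^r(d/p)\in V^\times$. After extending scalars to $V^s$, the element $\sigma/\lambda$ is the unique lift of $1$ on which $\varphi$ acts by $1/p$. It is therefore preserved by all cosimplicial maps.

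So we may identify $X^s\{j\}$ with $X^s$. The cosimplicial maps become those of $V^\bullet$ conjugated by $\lambda(z_0)^j$, and the Frobenius becomes
$$\varphi_j=d^{-j}\varphi .$$

### 2.2. Divided powers

By analogy with the $q$-divided powers of [BS], put
$$[m]!=\prod_{r\ge1}\varphi^r(E)^{\lfloor m/p^r\rfloor},\qquad \gamma_m=\frac{z^{nm}}{[m]!}\in V .$$
The constant term of $[m]!$ is $p^{v(m!)}$. We have $[pm]!=d^m\varphi([m]!)$, and so $\varphi(\gamma_m)=d^m\gamma_{pm}$. The first part of the next lemma is a form of the basis theorem in [AKN, §3].

**Lemma 2.1.** *The ideal $N^aD$ consists of the sums $\sum_{m\ge0}a_mE^{(a-m)_+}\gamma_m$ with $a_m\in A$. For $0\le r\le s$,*
$$D\cap z^{nr}V\cap[s]!^{-1}A=\sum_{r\le m\le s}A\gamma_m .\tag{2}$$

*Proof.* Since $z^n\in N^1D$, we have $\gamma_p=\varphi(z^n)/d\in D$. Suppose $\gamma_{p^r}\in D$ with $r\ge1$. Then $D$ contains
$$\frac{\varphi(\gamma_{p^r})-\gamma_{p^r}^p}{p}=\frac{d^{p^r}-\varphi^r(d)}{p}\,\gamma_{p^{r+1}} .$$
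The coefficient on the right lies in $A$ and has constant term $p^{p^r-1}-1$, so it is a unit. Hence all $\gamma_{p^r}$ lie in $D$. So do all $\gamma_m$, which are products of these.

By (I3b), $\operatorname{gr}_{\mathrm F}^wN^aD$ is generated by $p^{(a-m)_+}z^w/m!$, where $m=\lfloor w/n\rfloor$. Also $\varphi(z^w/m!)$ is $p^m$ times a generator of $\operatorname{gr}^{pw}_{\mathrm F}D$. Successively subtracting leading terms therefore shows that $N^aD=\{x\in D:\varphi(x)\in d^aD\}$. In particular $\gamma_m\in N^mD$.

Subtracting leading terms again gives the description of $N^aD$. It also shows that $D\cap z^{nr}V$ consists of the sums $\sum_{m\ge r}a_m\gamma_m$. If such a sum lies in $[s]!^{-1}A$, then its part with $m\ge s$ lies in $z^{ns}V\cap[s]!^{-1}A=A\gamma_s$. This proves (2). ∎

### 2.3. The operators $\nabla$ and $\Phi$

We recall the reduction to a square from [AKN], allowing denominators. A *denominator* is a finite product $\theta$ of elements $\varphi^r(d)$ with $r\ge0$. Let $B\subset V$ be the localization of $A$ at all denominators.

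For $k\geq0$, choose $y_k\in N^kA^1$ with leading term $(z_1-z_0)^k/k!$. Every $g\in V^1$ is uniquely a sum $\sum g_k(z_0)y_k$. By (I3b), $g\in N^aX^1$ if and only if $g_k\in N^{a-k}X$ for all $k$. Put $\operatorname{pr}(g)=g_1$, and define $\nabla_j:V\to V$ by applying $\operatorname{pr}$ to the twisted coboundary:
$$\nabla_jf=\operatorname{pr}\big(\lambda(z_0)^{-j}\lambda(z_1)^jf(z_1)-f(z_0)\big).$$

If $f$ has leading term $xz^w$ with $w\ge1$, then $\nabla_jf$ has leading term $wxz^{w-1}$. So $\nabla_j$ is surjective, and its kernel is the line spanned by $\lambda^{-j}$. This line is stable under $\varphi_j$. Hence there is a unique operator $\Phi_j$ on $V$ with
$$\Phi_j\nabla_j=\nabla_j\varphi_j .$$
On leading terms, for $w\geq 1$,
$$\nabla_j:\ xz^w\mapsto wxz^{w-1},\qquad \Phi_j:\ xz^{w-1}\mapsto p^{1-j}\varphi(x)z^{pw-1}.\tag{3}$$
We omit the index $j$ from $\nabla$ and $\Phi$ when it is clear.

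**Lemma 2.2.** *For $j\ge1$, the complex $\mathbb Z_p(j)(S)$ is naturally the total complex of*
$$\begin{array}{ccc}N^jX&\xrightarrow{\ \nabla\ }&N^{j-1}X\\ {\scriptstyle1-\varphi_j}\downarrow&&\downarrow{\scriptstyle1-\Phi}\\ X&\xrightarrow{\ \nabla\ }&X.\end{array}\tag{4}$$
*For every denominator $\theta$ and every $a\ge0$,*
$$\nabla(\theta^{-1}E^aA)\subset\theta^{-1}E^{(a-1)_+}A,\qquad \Phi(\theta^{-1}E^aA)\subset\varphi(\theta)^{-1}d^{\,a+1-j}A .\tag{5}$$

*Proof.* By (I3a), $\theta^{-1}N^aX^\bullet\{j\}$ is a cosimplicial module. The maps $\mathrm{id}$ and $\operatorname{pr}$, in degrees $0$ and $1$, define a map of complete filtered cochain complexes
$$\theta^{-1}N^aX^\bullet\{j\}\longrightarrow\big[\theta^{-1}N^aX\xrightarrow{\nabla}\theta^{-1}N^{a-1}X\big].\tag{6}$$
Here the filtration on the last term is shifted by one.

Pass to $\operatorname{gr}_{\mathrm F}$. Then $\lambda$ becomes $1$, and $\theta$ becomes a scalar. The map (6) becomes the usual map from the Čech–Alexander complex to the divided power de Rham complex, restricted to $\sum_r p^{(a-r)_+}J^{[r]}$. By the filtered divided power Poincaré lemma [BO, §§6–7], that map is a quasi-isomorphism on each $J^{[r]}/J^{[r+1]}$. These quotients are $W$-free, and the $J$-filtration is finite in each $\mathrm F$-degree. So (6) is a quasi-isomorphism.

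Since (6) is the identity in degree zero, $\operatorname{pr}$ identifies the $1$-cocycles of the source with $\theta^{-1}N^{a-1}X$. Every such cocycle is a coboundary in $V^\bullet\{j\}$, which has no higher cohomology. Therefore $\varphi_j$ on cocycles corresponds to $\Phi$.

Taking $\theta=1$ and using (I3c) gives (4). The first inclusion in (5) is contained in (6), since $N^aA=E^aA$. For the second, lift an element of $\theta^{-1}E^aA$ to a cocycle in $\theta^{-1}N^{a+1}A^1$, and apply (I3a). ∎

In particular, $\nabla$ and $\Phi$ preserve $B$. So they act on
$$B_c:=B/p^c=(W/p^c)((z)),$$
which contains $A_c:=A/p^c$.

## 3. A presentation of the even groups

Fix $i\ge1$ and put $j=i+1$. By (4),
$$K_{2i}(S;\mathbb Z_p)=X/\big(\nabla X+(1-\Phi)N^iX\big).$$
Define three finitely generated $A$-submodules of $B\cap D$:
$$P=\sum_{0\le m\le pi}A\gamma_m,\qquad Q=\sum_{0\le m\le i}AE^{i-m}\gamma_m,\qquad T=\sum_{i\le m\le pi}A\gamma_m .$$
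By (2), $P=D\cap[pi]!^{-1}A$, so $\nabla P\subset P$. Combining (3) with (5) gives
$$\nabla(zA\gamma_m)\subset A\gamma_m,\qquad \Phi(AE^{i-m}\gamma_m)\subset A\gamma_{pm},\tag{7}$$
the first for all $m$ and the second for $m\le i$. Thus we can form
$$C=P/\big(\nabla P+(1-\Phi)Q\big).$$

**Proposition 3.1.** *The inclusion $A\subset P$ induces a surjection $K_{2i}(\mathcal O;\mathbb Z_p)\to C$. The inclusion $P\subset D$ identifies $K_{2i}(R)$ with the quotient of $C$ by the image of $T$.*

*Proof.* We show by induction on $m\le pi$ that the image of $A\gamma_m$ in $C$ lies in the image of $A$. If $p\nmid m$, then $\gamma_m=z^n\gamma_{m-1}$ and there is nothing to prove. Let $m=pr$ with $1\le r\le i$. We claim that
$$A\gamma_m=\nabla(zA\gamma_m)+\Phi(AE^{i-r}\gamma_r).\tag{8}$$
Let $x\in W$ and $w\ge1$. By (3) and (7), modulo $z^wA\gamma_m$ we have
$$xz^{w-1}\gamma_m\equiv\begin{cases}\nabla\big((w+nm)^{-1}xz^w\gamma_m\big)&\text{if }p\nmid w,\\ \Phi\big(\varphi^{-1}(x)z^{w/p-1}E^{i-r}\gamma_r\big)&\text{if }p\mid w.\end{cases}$$
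Successive approximation proves (8). In $C$, the first summand of (8) vanishes, and the second has the same image as $AE^{i-r}\gamma_r$. Since $r<m$, this completes the induction.

For the second assertion, let $D'=D\cap z^{ni}V$. Then $D'\subset N^iD$. The operator $\Phi$ preserves $D'$ and strictly raises the order of vanishing, so $(1-\Phi)D'=D'$. We also have
$$N^iD=Q+D',\qquad D=P+(D\cap z^{ni+1}V),\qquad \nabla(D\cap z^{ni+1}V)\subset D'.$$
Therefore
$$K_{2i}(R)=(P+D')/\big(\nabla P+(1-\Phi)Q+D'\big).$$
Finally, $P\cap D'=T$ by (2). ∎

## 4. Proof of Theorem A

Proposition 3.1 and (I2) show that $K_{2i}(R)$ is a quotient of $K_{2i}(\mathcal O;\mathbb Z_p)\cong\mathbb Z/p^{\omega_i(L)}$. It remains to decide, for each $1\le c\le\omega_i(L)$, whether $K_{2i}(R)/p^c$ has order $p^c$. Fix such a $c$.

### 4.1. The Bott element

By (I1) and (I2), $H^0(\mathbb Z_p(i)(\mathcal O)/p^c)$ contains an element $b$ of order $p^c$. Concretely, $b\in E^iA_c$ is a $0$-cocycle of $A^\bullet\{i\}/p^c$, is nonzero modulo $p$, and satisfies
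$$\varphi(b)=d^ib .\tag{9}$$
So $b$ is a unit of $B_c$. By (9), its reduction modulo $p$ vanishes to order
$$\mu=\frac{pei}{p-1}.$$

For every $k\ge1$, we have the following identities of operators on $B_c$ (compare [KS, §2.1]):
$$\nabla_{k+i}\circ b=b\circ\nabla_k,\qquad \Phi_{k+i}\circ b=b\circ\Phi_k .\tag{10}$$
To see this, take the union of the maps (6) over all $\theta$, with $X=A$ and $a=0$. All terms are $p$-torsion free, so the result remains a quasi-isomorphism modulo $p^c$. Hence $\operatorname{pr}$ still identifies $1$-cocycles with $B_c$, and Frobenius with $\Phi$. Multiplication by $b$ is a cochain map from twist $k$ to twist $k+i$, and it commutes with $\operatorname{pr}$ and with Frobenius. This gives (10).

**Proposition 4.1.** *The quotient map $A_c\to K_{2i}(\mathcal O;\mathbb Z_p)/p^c\cong\mathbb Z/p^c$ extends to an additive map $\ell:B_c\to\mathbb Z/p^c$ that kills $\nabla_{i+1}B_c$ and $(1-\Phi_{i+1})B_c$. For $f\in B_c$,*
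$$\ell(fA_c)=0\iff f\in bA_c .$$

*Proof.* For $r\ge0$ put
$$G_r=A_c/\big(\nabla_{ri+1}A_c+(1-\Phi_{ri+1})E^{ri}A_c\big).$$
By (10), multiplication by $b$ defines maps $G_r\to G_{r+1}$. We have $G_0=0$, because $\Phi_1$ preserves $A$ and strictly raises the order of vanishing. For $r\ge1$ we have $G_r=K_{2ri}(\mathcal O;\mathbb Z_p)/p^c\cong\mathbb Z/p^c$, because $\omega_{ri}(L)\ge\omega_i(L)$.

We claim that $z^{r\mu-1}A_c$ surjects onto $G_r$ for $r\ge1$. It suffices to check this modulo $p$. Consider a monomial $xz^{w-1}$ with $1\le w<r\mu$.

* If $p\nmid w$, it is congruent to $\nabla_{ri+1}(xz^w/w)$ modulo $z^w$.
* If $p\mid w$, it is congruent to $\Phi_{ri+1}(g)$ modulo $z^w$, where $g=\varphi^{-1}(x)E^{ri}z^{w/p-1}$. In $G_r$ we may replace $\Phi_{ri+1}(g)$ by $g$. Modulo $p$, the order of $g$ is $eri+w/p-1$, and this exceeds $w-1$ because $w<r\mu$.

In both cases the monomial equals a series of higher order in $G_r/p$. This proves the claim.

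Since $b$ has order $\mu$ modulo $p$, the claim shows that $G_r\to G_{r+1}$ is surjective, hence bijective, for $r\ge1$. Use these maps to identify all $G_r$, $r\geq1$, with $G_1$. Define $\ell(f)$ to be the class of $b^{r-1}f$ in $G_r$ for large $r$.

The element $b/E^i$ is a nonunit of $A_c$, since $\mu>ei$. So some power of it is divisible by $z$. For each $f\in B_c$ we therefore have $b^{r-1}f\in E^{ri}A_c$ for large $r$. By (10), $\ell$ kills the images of $\nabla_{i+1}$ and $1-\Phi_{i+1}$.

Since $G_0=0$, we have $\ell(bA_c)=0$. Conversely, suppose $f\notin bA_c$. Every element of the module $B_c/bA_c\cong B_c/A_c$ is killed by a power of $(p,z)$. Its socle is simple, generated by $p^{c-1}z^{-1}b$. So
$$fA_c+bA_c\supset p^{c-1}z^{-1}bA_c=p^{c-1}z^{\mu-1}A_c .$$
By the claim with $r=1$, the map $\ell$ is nonzero on the right side. Hence $\ell(fA_c)\neq0$. ∎

The restriction of $\ell$ to $P$ factors through $C/p^c$, and the composite
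$$K_{2i}(\mathcal O;\mathbb Z_p)/p^c\twoheadrightarrow C/p^c\xrightarrow{\ \ell\ }\mathbb Z/p^c$$
is bijective. So both arrows are bijective. By Proposition 3.1, $K_{2i}(R)/p^c\cong(\mathbb Z/p^c)/\ell(T)$. We conclude:
$$|K_{2i}(R)|\ge p^c\iff\gamma_m\in bA_c\ \text{ for all } i\le m\le pi .\tag{11}$$

### 4.2. Pole orders

**Lemma 4.2.** *The right side of (11) holds if and only if $n/e\ge c+h(i)$.*

*Proof.* For an integer $\sigma\ge1$, let $\Lambda_\sigma=A_c[p/z^\sigma]\subset B_c$. It consists of the series $\sum x_wz^w$ with $w+\sigma v(x_w)\ge0$ whenever $x_w\ne0$. We use three immediate properties:

* $\Lambda_\sigma\subset z^{-(c-1)\sigma}A_c$.
* An element of $\Lambda_\sigma$ is a unit if it reduces to a unit of $\mathbb F_q[[z]]$.
* $\varphi(f)\in\Lambda_{p\sigma}$ if and only if $f\in\Lambda_\sigma$.

Since $E$ is Eisenstein, for $\sigma=ep^r$ we have
$$\varphi^r(E)/z^\sigma=x+g\,p/z^\sigma\in\Lambda_\sigma^\times,\qquad x\in W^\times,\ g\in A^\times .\tag{12}$$

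Put $U=b/z^\mu$. It reduces to a unit of $\mathbb F_q[[z]]$, so $U\in\Lambda_{ep^r}$ for large $r$. By (9), $\varphi(U)=(d/z^{pe})^iU$. Thus $U\in\Lambda_{ep^r}$ implies $U\in\Lambda_{ep^{r-1}}$ whenever $r\ge1$. It follows that $U\in\Lambda_e^\times$.

Now let $p^s\le m<p^{s+1}$. By what we have just shown,
$$\gamma_m/b=z^{k_m}U_m,\qquad U_m\in\Lambda_{ep^s}^\times,$$
where
$$k_m=nm-\mu-e\sum_{r=1}^sp^r\lfloor m/p^r\rfloor\ \ge\ nm-\mu-esm .$$
So $\gamma_m\in bA_c$ as soon as $k_m\ge(c-1)ep^s$. This holds if
$$\frac ne\ge c-1+s+\frac{pi}{(p-1)m}.\tag{13}$$

For $i\le m\le pi$, the integer $s$ is $\alpha$ or $\alpha+1$, where $\alpha=\lfloor\log_pi\rfloor$. If $s=\alpha$, then $m\ge i$ bounds the right side of (13) by $c+\alpha+1/(p-1)\le c+h(i)$. If $s=\alpha+1$, then $m\ge p^{\alpha+1}$ bounds it by $c+h(i)$. This proves sufficiency.

For necessity, take $s=\alpha+1$, $m=p^s$ and $\sigma=ep^s$. Then $i<m\le pi$. The factor $\varphi^s(E)$ occurs exactly once in $[m]!$. So $U_m$ is a unit of $\Lambda_{\sigma/p}$ times the inverse of (12). Expanding that inverse as a geometric series shows that the coefficient of $z^{-(c-1)\sigma}$ in $U_m$ is a unit times $p^{c-1}$. Hence $\gamma_m\in bA_c$ forces
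$$np^s-\mu-esp^s\ge(c-1)ep^s .$$
This is the inequality $n/e\ge c+h(i)$. ∎

Theorem A follows from (11), Lemma 4.2 and (1). ∎

### 4.3. Proof of Corollary C

The kernel in question is the cokernel of $K_{2i}(\mathcal O_F)\to K_{2i}(\mathcal O_F/I)$. Primes not above $p$ contribute nothing to the $p$-part of the target. The Quillen–Lichtenbaum isomorphisms [W, §§VI.7–8] identify
$$K_{2i}(\mathcal O_F)\otimes\mathbb Z_p\cong H^2(\mathcal O_F[1/p],\mathbb Z_p(i+1)),\qquad K_{2i}(\mathcal O_{F_{\mathfrak p}};\mathbb Z_p)\cong H^2(F_{\mathfrak p},\mathbb Z_p(i+1)).$$
The Poitou–Tate sequence therefore ends with
$$K_{2i}(\mathcal O_F)\otimes\mathbb Z_p\to\bigoplus_{\mathfrak p\mid p}K_{2i}(\mathcal O_{F_{\mathfrak p}};\mathbb Z_p)\to H^0(F,\mathbb Q_p/\mathbb Z_p(-i))^\vee\to0 .$$
The last group is $\mathbb Z/p^{\omega_i(F)}$, and by local duality each summand surjects onto it.

By Theorem A, the $p$-part of $K_{2i}(\mathcal O_F/I)$ is obtained from the middle term by reducing the summand at $\mathfrak p$ modulo $p^{t_{\mathfrak p}}$. Here $t_{\mathfrak p}$ is the exponent in Theorem A, taken to be zero if $\mathfrak p\nmid I$. So the cokernel is the quotient of $\mathbb Z/p^{\omega_i(F)}$ by all the $p^{t_{\mathfrak p}}$. Since $\omega_i(F)\le\omega_i(F_{\mathfrak p})$, this is the stated group. ∎

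## 5. Proof of Theorem B

Take $L=\mathbb Q_p$, $\pi=-p$ and $E=z+p$. Fix $n\ge2$ and $j\ge1$. Throughout this section $\nabla=\nabla_j$ and $\Phi=\Phi_j$.

The group $K_{2j-1}(R)$ is finite and $H^0(\mathbb Z_p(j)(R))=0$. Hence $r_j=\dim H^0(\mathbb Z_p(j)(R)/p)$. By (4), this is the dimension of the common kernel of
$$\nabla:N^jD/p\to N^{j-1}D/p\qquad\text{and}\qquad\Psi=1-\varphi_j:N^jD/p\to D/p .$$

Write $\langle w\rangle=z^w\mathbb F_p[[z]]\subset B_1=\mathbb F_p((z))$. Put $\delta_l=p+p^2+\dots+p^l$, with $\delta_0=0$ and $\delta_\infty=\infty$.

### 5.1. Monomials

For $w\in\mathbb Z$ define
$$u(w)=w-\frac{pj}{p-1}\in\mathbb Z_{(p)},\qquad l(w)=v(u(w)),\qquad w^*=w+\delta_{l(w)} .$$
The next lemma is a form of the Bökstedt–Madsen pattern of differentials [BM], [LW].

**Lemma 5.1.** *In $B_1$, if $u(w)\neq0$ then $\nabla z^w$ has leading term $p^{-l(w)}u(w)z^{w^*-1}$. If $u(w)=0$ then $\nabla z^w=0$. Distinct $w$ have distinct $w^*$. Consequently $\nabla f\in\langle t\rangle$ if and only if $w^*>t$ for every monomial $z^w$ occurring in $f$.*

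*Proof.* Apply (3) and (5) with $\theta$ a power of $d\equiv z^p$. For all $w\in\mathbb Z$, we get $\nabla\langle w\rangle\subset\langle w-1\rangle$ and $\nabla z^w\equiv wz^{w-1}\bmod\langle w\rangle$. We also find that $\Phi$ sends a leading term $xz^{w-1}$ to $xz^{p(w-j+1)-1}$. This settles the case $l(w)=0$.

If $l(w)>0$, write $w=p(w_1-j)$. Then $z^w=\varphi_j(z^{w_1})$ and $u(w)=pu(w_1)$. For finite $l(w)$, the formula follows by induction from $\nabla\varphi_j=\Phi\nabla$ and
$$w^*=p(w_1^*-j+1).\tag{14}$$
If $u(w)=0$, then $w_1=w$, so $\nabla z^w\in\langle w-1\rangle$ is fixed by $\Phi$. But $\Phi$ strictly raises orders on $\langle w-1\rangle$, so $\nabla z^w=0$.

Finally, $w^*-p(j-1)/(p-1)=u(w)+p^{l(w)+1}/(p-1)$ has valuation $l(w)$. So $w^*$ determines $l(w)$, and hence $w$. ∎

We will also use the following observation:
$$\text{if } w^*=y+\delta_s \text{ and } l(w)<s, \text{ then } l(y)=l(w).\tag{15}$$
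Indeed, $w-y=\delta_s-\delta_{l(w)}$ is divisible by $p^{l(w)+1}$.

### 5.2. Partial sums

Fix $a\in\{0,j\}$. Put $g_m=E^{(a-m)_+}\gamma_m$ and $g'_m=E^{(a-1-m)_+}\gamma_m$. In $B_1$ we have $g_m=z^{\nu(m)}$, where
$$\nu(m)=(a-m)_++\nu_0(m),\qquad \nu_0(m)=nm-\sum_{r\ge1}p^r\lfloor m/p^r\rfloor=\sum_sm_sp^s(n-s).$$
Here the $m_s$ are the base $p$ digits of $m$. For $m\ge1$, let $\tau(m)$ and $\tau'(m)$ be the orders of $z^ng_{m-1}$ and $z^ng'_{m-1}$ in $B_1$. Then
$$\tau'(m)=n+\nu_0(m-1)+(a-m)_+=\nu(m)+\delta_{v(m)},\qquad \tau(m)=\begin{cases}\tau'(m)+1&\text{if }m\le a,\\ \tau'(m)&\text{if }m>a.\end{cases}$$

For $\xi=\sum a_mg_m\in N^aD$, consider the partial sums $\eta_m=\sum_{r<m}a_rg_r$. They satisfy
$$\eta_m\in z^{-n(m-1)}g_{m-1}A,\qquad \xi-\eta_m\in z^{nm}V .\tag{16}$$
These two conditions determine $\eta_m$ modulo $z^ng_{m-1}A$. In particular, $\xi=0$ if and only if $\eta_m\in z^ng_{m-1}A$ for all $m\ge1$. Reducing this presentation modulo $p$, we obtain
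$$N^aD/p=\frac{\{(\eta_m)_{m\ge1}\text{ in }B_1:\ \eta_{m+1}-\eta_m\in\langle\nu(m)\rangle\text{ for all }m\ge0\}}{\prod_{m\ge1}\langle\tau(m)\rangle},\tag{17}$$
where $\eta_0=0$. The same description applies to $N^{a-1}D/p$, with denominator $\prod\langle\tau'(m)\rangle$.

In these terms, the inclusion $N^jD\subset D$ is the identity on sequences, and
$$(\varphi_j\eta)_m=\varphi_j(\eta_{\lceil m/p\rceil}).\tag{18}$$
Let $c_m$ be the coefficient of $z^{\nu(m)}$ in $\eta_{m+1}-\eta_m$, and put $n_m=nm/p^{v(m)}$. Then
$$(\nabla\eta)_m\equiv\nabla(\eta_m)+n_mc_mz^{\tau'(m)-1}\pmod{\langle\tau'(m)\rangle}.\tag{19}$$
Indeed, (3) gives $\nabla(\xi-\eta_m)\equiv n_ma_m(0)z^{n-1}g'_{m-1}$ modulo $z^{nm}V$. Together with (5), this shows that $\nabla\eta_m+n_ma_m(0)z^{n-1}g'_{m-1}$ satisfies the conditions (16) for $\nabla\xi\in N^{a-1}D$.

Let $\mathcal H^a\subset N^aD/p$ be the subspace where $\nabla\eta=0$ and $c_0=0$. For $\xi\in N^jD$, the constant term of $(1-\varphi_j)\xi$ is $(p^j-1)a_0(0)$. So $\Psi\eta=0$ forces $c_0=0$, and
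$$r_j=\dim\ker(\Psi:\mathcal H^j\to\mathcal H^0).$$

### 5.3. Blocks

Call an integer $m\ge0$ a *cut* (for $a$) if $p^n\mid m$, or if $p^{n-1}\mid m$ and $m\le a$. For $m\ge1$, define $m^-$ and $\beta(m)$ as follows.

* If $m$ is a cut, $m^-$ is the preceding cut, and $\beta(m)=\nu(m^-)$.
* Otherwise $m^-=m-p^{v(m)}$, and $\beta(m)=\nu(m)$.

Let $\chi_m$ be the indicator sequence of the interval $(m^-,m]$. Each of these intervals lies between two consecutive cuts. By triangularity, every sequence in $B_1$ has a unique expression $\eta=\sum_{m\ge1}f_m\chi_m$ with $f_m\in B_1$.

**Lemma 5.2.** *Let $m\ge1$.*

1. *If $m$ is not a cut, then $\nu(m^-)<\nu(m)$.*
2. *If $m$ is a cut, then $\nu(m^-)\ge\nu(m)$. The difference $\tau'(m)-\beta(m)$ equals $\delta_{n-1}$ if $m\le a$. If $m>a$, it equals $\delta_n-(a+p^n-m)_+$, which exceeds $\delta_{n-1}$.*
3. *If $m^-<r<m$, then $\tau'(r)<\tau'(m)$, and hence $\tau(r)\le\tau(m)$.*

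*Proof.* If $p^s\mid m$ and $0\le y<p^s$, the formulas for $\nu_0$ give
$$\nu_0(m)-\nu_0(m-p^s)=p^s(n-s)+\delta_s-\delta_{v(m)},\qquad \nu_0(m-1)-\nu_0(m-1-y)=\nu_0(y).$$

For part 1, take $s=v(m)\le n-1$. From $m^-$ to $m$, the function $\nu_0$ increases by $p^s(n-s)$. The term $(a-m)_+$ decreases by at most $p^s$, and by less than $p^s$ if $m>a$. Since $s=n-1$ forces $m>a$, part 1 follows.

For part 2 with $m\le a$, take $s=n-1$ to get $\nu(m)-\nu(m^-)=\delta_{n-1}-\delta_{v(m)}$. This difference is zero when $v(m)=n-1$. So for a cut $m>a$ we have $\nu(m^-)=\nu(m-p^n)$. Taking $s=n$ then gives $\nu(m)-\nu(m^-)=\delta_n-\delta_{v(m)}-(a+p^n-m)_+$. Part 2 follows in both cases.

For part 3, put $y=m-r$. Then
$$\tau'(m)-\tau'(r)=\nu_0(y)-\big((a-r)_+-(a-m)_+\big).$$
If $m>a$, the bracket is less than $y$, and $\nu_0(y)\ge y$ because $y<p^n$. If $m\le a$, the bracket equals $y$, and $\nu_0(y)\ge2y$ because $y<p^{n-1}$. ∎

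We now rewrite (17) in the coordinates $f_m$. With $f_0=0$, we have
$$\eta_{m+1}-\eta_m=-f_m+\sum_{r^-=m}f_r .\tag{20}$$
The conditions on $\eta$ in (17) are equivalent to the conditions $f_m\in\langle\beta(m)\rangle$. Sufficiency holds because $\beta(m)=\max(\nu(m),\nu(m^-))$. For necessity, apply (20) first to the non-cuts, by descending induction between consecutive cuts, and then to the cuts, by ascending induction.

By Lemma 5.2(3) and descending induction between cuts, $\eta\in\prod\langle\tau(m)\rangle$ if and only if $f_m\in\langle\tau(m)\rangle$ for all $m$. The same holds for $\tau'$. Thus
$$N^aD/p=\prod_{m\ge1}\langle\beta(m)\rangle/\langle\tau(m)\rangle .$$

By Lemma 5.2(3) again, the last term of (19) may be replaced by $n_mc_mz^{\tau'(m)-1}\chi_m$. So the equation $\nabla\eta=0$ becomes
$$\nabla f_m+n_mc_mz^{\tau'(m)-1}\in\langle\tau'(m)\rangle\qquad\text{for all }m\ge1.\tag{21}$$

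**Proposition 5.3.** *We have $\mathcal H^a=\prod_{m\ge1}H^a_m$, where $H^a_m\subset\langle\beta(m)\rangle/\langle\tau(m)\rangle$ is spanned by the monomials $z^w$ with*
$$\beta(m)<w<\tau(m),\qquad w^*>\tau'(m),$$
*together with $z^{\beta(m)}$ in exactly the following cases:*

* *$m$ is not a cut, and $u(\beta(m))\equiv nm\pmod{p^{v(m)+1}}$;*
* *$m$ is a cut, $m^->0$, $p\mid n$, and $\beta(m)^*>\tau'(m)$.*

*Proof.* Let $x_m$ be the coefficient of $z^{\beta(m)}$ in $f_m$. By Lemma 5.1, (21) implies that every monomial $z^w$ of $f_m$ satisfies $w^*\ge\tau'(m)$.

*Non-cuts.* Here $c_m=-x_m$, by (20) and Lemma 5.2(1). Write $\beta=\beta(m)$ and $s=v(m)$, so that $\tau'(m)=\beta+\delta_s$.

If $l(\beta)<s$, then $\beta^*<\tau'(m)$, so $x_m=0$. Then (21) says that $w^*>\tau'(m)$ for all monomials of $f_m$. The congruence in the statement fails in this case, as it should.

If $l(\beta)\ge s$, then (15) shows that no $w>\beta$ has $w^*=\tau'(m)$. So (21) says that $w^*>\tau'(m)$ for all monomials with $w>\beta$, and that $(p^{-s}u(\beta)-n_m)x_m=0$. This is the assertion.

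*Cuts.* Write $m^+$ for the cut following $m$. By (20), $c_0=x_{0^+}$, and $c_m$ equals $x_{m^+}$ or $x_{m^+}-x_m$. If $p\mid n$, all $n_m$ vanish modulo $p$, and the assertion follows from Lemma 5.1.

Suppose $p\nmid n$. It suffices to show that $x_m=0$ at every cut, since then $c_m=0$ at every cut and Lemma 5.1 applies again. We know $x_{0^+}=0$. Suppose that $x_m=0$ but $x_{m^+}\ne0$. Put $s=n-1$ if $m\le a$, and $s=n$ otherwise.

By (21), $f_m$ contains a monomial $z^w$ with $w>\beta(m)$ and $w^*=\tau'(m)=\nu(m)+\delta_{v(m)}$. Lemma 5.2(2) gives $l(w)<s\le v(m)$. Hence $l(\nu(m))<s$ by (15).

On the other hand, $z^{\nu(m)}$ occurs in $f_{m^+}$. Therefore $\delta_{l(\nu(m))}\ge\tau'(m^+)-\beta(m^+)>\delta_{s-1}$, a contradiction. ∎

### 5.4. The Frobenius equation

Let $M$ be the least multiple of $p^n$ greater than $j$, so that $\rho=j+p^n-M$.

**Lemma 5.4.**

1. *If $p\nmid m$, then $H^0_m=0$. For $1\le m\le j$, the map $\varphi_j:H^j_m\to H^0_{pm}$ is bijective.*
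2. *If $m>j$ and $m\ne M$, then $H^j_m=H^0_m$.*
3. *$H^j_M$ is a subspace of $H^0_M$. Its codimension is $1$ if $p\kappa<\rho$, and $0$ otherwise.*

*Proof.* If $a=0$ and $p\nmid m$, then $\beta(m)=\tau(m)$, so $H^0_m=0$.

Let $m\le j$. Then $m$ is a cut for $j$ if and only if $pm$ is a cut for $0$, and the interval of $pm$ is $p$ times the interval of $m$. On exponents, $\varphi_j$ acts by $w\mapsto p(w-j)$. This map carries $\beta(m),\tau(m)$ for $a=j$ to $\beta(pm),\tau(pm)$ for $a=0$, and it multiplies $u(w)$ by $p$. By (14), it matches the conditions in Proposition 5.3.

Every exponent occurring in $H^0_{pm}$ is divisible by $p$, because it either equals $\beta(pm)$ or satisfies $w^*>\tau(pm)>w$. This proves part 1. Part 2 is immediate from the definitions.

Part 3 is also immediate when $\rho=0$. Let $\rho>0$ and put $\beta_0=\nu_0(M-p^n)$. By Lemma 5.2(2), $\beta(M)$ is $\beta_0$ for $a=0$ and $\beta_0+\rho$ for $a=j$. In both cases $\tau(M)=\tau'(M)=\beta_0+\delta_n$.

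The digit formula shows that $p^{n+1}\mid\beta_0$. So for $0\le y\le p^n$, the inequality $(\beta_0+y)^*>\tau'(M)$ holds exactly when $y=p\kappa$. Also $p\kappa\ne\rho$, since equality would give $pj/(p-1)\equiv j\pmod{p^n}$, and hence $\rho=0$. Part 3 follows. ∎

We next describe the two terms of $\Psi$ in block coordinates.

*The inclusion* sends $f\chi_m$ to an element whose $m$-th coordinate is $f$. Its other nonzero coordinates have indices $r$ with $r<m$ and $r\le j$. Indeed, the intervals for $a=j$ and $a=0$ can differ only when $p^n\mid m$ and $m\le M$. In that case their difference is a union of intervals $(r-p^{n-1},r]$ with $r\le j$ and $v(r)=n-1$.

*The map $\varphi_j$* sends $f\chi_m$ to $\varphi_j(f)$ times the indicator of $(pm^-,pm]$, by (18). This indicator is $\chi_{pm}$ unless $m$ is a cut greater than $j$. In that case it is the sum of the $\chi_r$ over the multiples $r$ of $p^n$ in $(pm^-,pm]$.

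Two restrictions of $\Psi$ are therefore bijective, by triangularity:
$$\prod_{m>M}H^j_m\to\prod_{m>M}H^0_m,\qquad \bigoplus_{m\le j/p}H^j_m\to\bigoplus_{m\le j}H^0_m .$$
In the first, the inclusion is the identity and $\varphi_j$ strictly raises indices. In the second, $\varphi_j$ is bijective by Lemma 5.4(1), and the inclusion does not raise indices.

Dividing out these subspaces, we find that $\ker\Psi$ is isomorphic to the kernel of
$$\overline\Psi:\bigoplus_{j/p<m\le M}H^j_m\longrightarrow\bigoplus_{j<m\le M}H^0_m .$$
For $j<m<M$, the $m$-th component of $\overline\Psi$ is $f_m-\varphi_jf_{m/p}$, where $f_{m/p}=0$ if $p\nmid m$. These equations determine the $f_m$ with $j<m<M$ uniquely from the $f_m$ with $j/p<m\le j$. Only the equation at $M$ remains. Put
$$\Sigma=\sum_{j/p<m\le j}\dim H^j_m .$$

**Case $j\ge p^{n-1}$.** For $a=j$, the cut preceding $M$ is $M^-=p^{n-1}\lfloor j/p^{n-1}\rfloor$. The integer $pM^-$ is a multiple of $p^n$ greater than $j$, so $pM^-\ge M$. Thus $M/p\le j$, and the last equation is $f_M=\varphi_jf_{M/p}$. By Lemma 5.4, $r_j=\Sigma-1$ if $p\kappa<\rho$, and $r_j=\Sigma$ otherwise.

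**Case $j<p^{n-1}$.** Now $M=p^n$ and $M^-=0$. With $\alpha=\lfloor\log_pj\rfloor\le n-2$, the last equation is
$$(1-\varphi_j)f_M=\varphi_j^{\,n-\alpha}f_{p^\alpha}.\tag{22}$$
We have $(p-1)\kappa\ge j$, so $p\kappa>j=\rho$ and $H^j_M=H^0_M$. By the proof of Lemma 5.4(3), the least exponent in this space is $p\kappa\ge pj/(p-1)$. The map $\varphi_j$ raises an exponent $w$ by $(p-1)u(w)$.

If $p-1\nmid j$, then $\varphi_j$ is nilpotent on $H^0_M$. So (22) determines $f_M$, and $r_j=\Sigma$.

Let $j=(p-1)k$. Then $\kappa=k$, and $\varphi_j$ fixes $z^{pk}$ and is nilpotent on the span of the other monomials. So $1-\varphi_j$ has a one-dimensional kernel, and (22) is solvable exactly when $z^{pk}$ does not occur in $f_{p^\alpha}$. Therefore $r_j=\Sigma$ if $z^{pk}$ is one of the basis monomials of $H^j_{p^\alpha}$, and $r_j=\Sigma+1$ otherwise.

To decide this, note that $pk=j+k$, that $k\le1+\delta_\alpha<2p^\alpha$, and that
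$$\beta(p^\alpha)=j+p^\alpha(n-1-\alpha),\qquad \tau(p^\alpha)=\beta(p^\alpha)+1+\delta_\alpha>pk .$$
So $pk\ge\beta(p^\alpha)$ exactly when $k\ge p^{n-2}$, with equality exactly when $k=p^{n-2}$. Since $u(pk)=0$, Proposition 5.3 shows that $z^{pk}$ is a basis monomial exactly when $k>p^{n-2}$, or when $k=p^{n-2}$ and $p\mid n$.

We have now accounted for the values $\varepsilon=1$ and $\varepsilon=-1$ in the first and third cases of Theorem B.

### 5.5. Counting

It remains to compute $\Sigma$. Let $a=j$ and $j/p<m\le j$, and put $s=\min(v(m),n-1)$. Then $\tau'(m)=\beta(m)+\delta_s$ and $\tau(m)=\tau'(m)+1$.

First count the basis monomials with $w>\beta(m)$. Write $w=\tau'(m)-y$ with $0\le y<\delta_s$. For $\delta_{r-1}\le y<\delta_r$, the condition $w^*>\tau'(m)$ says that $l(w)\ge r$. Exactly one of these $p^r$ consecutive values of $w$ satisfies it. So there are $s$ such monomials. Summing over $m$ gives
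$$\sum_{r=1}^{n-1}\Big(\Big\lfloor\frac j{p^r}\Big\rfloor-\Big\lfloor\frac j{p^{r+1}}\Big\rfloor\Big)=\Big\lfloor\frac jp\Big\rfloor-\Big\lfloor\frac j{p^n}\Big\rfloor .$$

Next consider $z^{\beta(m)}$ when $m$ is not a cut, that is, when $v(m)\le n-2$. We have
$$u(\beta(m))=\nu_0(m)-m-\frac j{p-1},\qquad \nu_0(m)\equiv(n-v(m))m\pmod{p^{v(m)+1}}.$$
The congruence in Proposition 5.3 therefore becomes $j\equiv(v(m)+1)m\pmod{p^{v(m)+1}}$. This gives the cardinality in Theorem B.

Finally, let $m$ be a cut. The condition $\beta(m)^*>\tau'(m)$ says that $p^n$ divides $\nu_0(m^-)-m^--j/(p-1)$. The digit formula gives $p^n\mid\nu_0(m^-)-m^-$, so the condition is $p^n\mid j$. In that case $m^-\ge j/p>0$, and there are $(p-1)j/p^n$ cuts in $(j/p,j]$. They contribute exactly when $p\mid n$. This is the second case of $\varepsilon$, and Theorem B is proved. ∎

**Remark.** Hahn, Levy and Senger leave open whether $\partial\in\pi_{-1}\mathrm{TC}(\mathbb Z/p^n)/p$ is killed by $v_1^{p^{n-2}}$. Equation (22) decides the corresponding question in mod $p$ syntomic cohomology. By [KS, §2], $\partial v_1^k$ is represented by $z^{pk}$ in the lower left corner of (4). For $j=(p-1)k<p^{n-1}$, this class vanishes exactly when $z^{pk}$ is a basis monomial of $H^j_{p^\alpha}$. Hence $\partial v_1^{p^{n-2}}=0$ if and only if $p\mid n$.

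## References

[An] V. Angeltveit, *On the algebraic K-theory of Witt vectors of finite length*, preprint.

[AKN] B. Antieau, A. Krause, T. Nikolaus, *On the K-theory of $\mathbb Z/p^n$*, arXiv:2405.04329.

[AKN1] B. Antieau, A. Krause, T. Nikolaus, *On the K-theory of $\mathbb Z/p^n$ – announcement*, arXiv:2204.03420.

[AKN2] B. Antieau, A. Krause, T. Nikolaus, *Prismatic cohomology relative to $\delta$-rings*, 2023.

[BaMS] H. Bass, J. Milnor, J.-P. Serre, *Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$*, Publ. Math. IHÉS 33 (1967).

[BM] M. Bökstedt, I. Madsen, *Topological cyclic homology of the integers*, Astérisque 226 (1994).

[BMS] B. Bhatt, M. Morrow, P. Scholze, *Topological Hochschild homology and integral $p$-adic Hodge theory*, Publ. Math. IHÉS 129 (2019).

[BO] P. Berthelot, A. Ogus, *Notes on crystalline cohomology*, Princeton University Press, 1978.

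[BS] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022).

[DS] R. K. Dennis, M. R. Stein, *$K_2$ of discrete valuation rings*, Adv. Math. 18 (1975).

[HLS] J. Hahn, I. Levy, A. Senger, *Crystallinity for syntomic cohomology, étale cohomology, and algebraic K-theory*, arXiv:2409.20543.

[HM1] L. Hesselholt, I. Madsen, *Cyclic polytopes and K-theory of truncated polynomial algebras*, Invent. Math. 130 (1997).

[HM2] L. Hesselholt, I. Madsen, *On the K-theory of local fields*, Ann. of Math. 158 (2003).

[KN] A. Krause, T. Nikolaus, *Bökstedt periodicity and quotients of DVRs*, arXiv:1907.03477.

[KS] A. Krause, A. Senger, *Exact bounds for even vanishing of $K_*(\mathbb Z/p^n)$*, arXiv:2409.20523.

[LW] R. Liu, G. Wang, *Topological cyclic homology of local fields*, arXiv:2012.15014.

[Q] D. Quillen, *On the cohomology and K-theory of the general linear groups over a finite field*, Ann. of Math. 96 (1972).

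[W] C. Weibel, *The K-book*, Graduate Studies in Mathematics 145, AMS, 2013.
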